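\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,fullpage}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem*{TheoremSN}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Fp{{\mathbb F}_p}
\def\A{{\mathfrak A}}
\def\Ll{{\mathfrak L}}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\E{{\mathcal E}}
\def\G{{\mathcal G}}
\def\NN{{\mathcal N}}
\def\RR{{\mathcal R}}
\def\Gal{{\rm Gal}}
\def\Gl{{\rm Gl}}
\def\Cl{{\rm Cl}}
\def\gr{{\rm gr}}
\def\wt{{\rm wt}}
\def\cost{{\rm cost}}
\def\nc#1{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Infinite tame towers without analytic quotients]{Infinite tame towers without infinite analytic quotients over every number field}
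\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_S^T(K)$ be the Galois group of the maximal pro-$p$ extension of a number field $K$ unramified outside a finite tame set $S$ and totally split at a finite set $T$. For an automorphism $\sigma$ of $K$, Hajir and Maire found positive-density families of sets $S$ for which $\sigma$ has many fixed points and a certain class of $\sigma$-stable uniform quotients cannot occur. We construct families in which $G_S^T(K)$ is infinite and \emph{every} $p$-adic representation, of any dimension, has finite image. Either of the two sets can be prescribed. In particular, every tame Golod--Shafarevich tower can be cut down to such a tower by splitting finitely many primes. If $K$ has large degree and class number prime to $p$, there are such families with $T=\emptyset$. The results hold for all $p$, and also for Boston's extension of the Fontaine--Mazur conjecture.
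\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $p$ be a prime and $K$ a number field. Let $S$ and $T$ be disjoint finite sets of primes of $K$, with $S$ \emph{tame}, that is, prime to $p$. We write $K_S^T$ for the maximal pro-$p$ extension of $K$ unramified outside $S$ in which $T$ and the archimedean places split completely, and $G_S^T(K)$ for its Galois group. Empty sets are omitted from the notation, and a set of primes of a subfield also denotes the set of primes above it. By class field theory, $G_S^T(K)$ is finitely generated and \emph{FAb}: its open subgroups have finite abelianization.

The Golod--Shafarevich theorem shows that $G_S^T(K)$ is often infinite. Nevertheless, the Tame Fontaine--Mazur conjecture \cite[Conjecture 5a]{FM} predicts that its $p$-adic representations have finite image. Boston \cite{Bo2} predicts the same over all complete Noetherian local rings with finite residue field of characteristic $p$.

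\subsection{A sample result}
Here is a special case of Theorem \ref{B} below.

\begin{TheoremSN}
Let $p$ be odd and let $S$ be any finite set of at least five primes congruent to $1$ modulo $p$. There are infinitely many finite sets $T$ of primes such that
\begin{enumerate}
\item[(i)] $G_S^T(\Q)$ has the same abelianization as $G_S(\Q)$;
\item[(ii)] $G_S^T(\Q)$ is infinite;
\item[(iii)] for all $m$, every continuous $\rho:G_S^T(\Q)\to\Gl_m(\overline\Q_p)$ has finite image.
\end{enumerate}
\end{TheoremSN}

\subsection{Motivation}
Boston \cite{Bo1,Bo2} excluded uniform quotients that are stable under an automorphism $\sigma$ of $K$ acting without fixed points. Hajir and Maire \cite{HM} allowed fixed points. Their Theorem A concerns a quadratic extension $K/k$, with $p$ odd and prime to the class number of $k$, and a large set $T$ of split primes for which $K^T$ is the Hilbert $p$-class field of $K$. It produces $s$ sets of primes of positive density with the following property. If $S$ contains one prime from each set, then $\sigma$ has $s$ independent fixed points on the Frattini quotient of $G_S^T(K)$, and no representation has an image which is uniform, $\sigma$-stable and ``fixed-point-mixing modulo Frattini''.

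Labute \cite{La} used linking numbers to exclude representations that are trivial modulo $p$. Feuerpfeil \cite{Fe} recently refined this method and found infinite groups $G_S(K)$ with no non-trivial uniform quotient. As he points out, this is weaker than having no infinite analytic quotient. Automorphic methods settle many cases in dimension two; see \cite{AC,Lu2}. All these results restrict the dimension or the shape of the image. Our aim is to remove both restrictions, over a prescribed base field.

\section{Presentation of results}

\subsection{A key definition}

\begin{defi}
A pro-$p$ group $G$ has \emph{property (FM)} if every continuous homomorphism $G\to\Gl_m(\Lambda)$ has finite image. Here $m$ is arbitrary, and $\Lambda$ is either $\overline\Q_p$ or a complete Noetherian local ring with finite residue field of characteristic $p$.
\end{defi}

Such a group has no infinite analytic quotient, and so no non-trivial uniform quotient. If an open subgroup of $G$ has property (FM), then so does $G$.

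\subsection{When $T$ is prescribed}
Let $K/k$ be a finite Galois extension, possibly trivial, and let $S,T$ be disjoint finite sets of primes of $k$, with $S$ tame. Put
$$u=|T|+r_1(k)+r_2(k).$$
Let $\nu$ be the number of places of $k$ that lie in $S$, or ramify in $K$, or lie in $T$ and do not split completely in $K$. Real places that become complex count as ramified.

\begin{Theorem}\label{A}
Suppose that $g=[K_S^T:k]$ is finite. There is a constant $A(g,\nu)$, depending only on $g$ and $\nu$, with the following property. If $s\geq0$ and $u\geq s^2+A(g,\nu)$, there are a finite tame set $S_0$ and pairwise disjoint positive-density sets $\mathcal S_1,\dots,\mathcal S_s$ of tame primes of $k$ such that, for all $\Sigma=S\cup S_0\cup\{q_1,\dots,q_s\}$ with $q_j\in\mathcal S_j$:
\begin{enumerate}
\item[(i)] the inertia groups at $q_1,\dots,q_s$ give $s$ independent fixed points of $\Gal(K/k)$ in the Frattini quotient of $G_\Sigma^T(K)$;
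\item[(ii)] $G_\Sigma^T(K)$ is infinite;
\item[(iii)] $G_\Sigma^T(K)$ has property (FM).
\end{enumerate}
\end{Theorem}

This applies in the setting of \cite[Theorem A]{HM}, where $S=\emptyset$ and $g,\nu$ do not depend on $T$. All three conditions on the image disappear, as do the assumptions on $p$, on $[K:k]$ and on the class number of $k$. In exchange we need the fixed auxiliary set $S_0$, and our bound is quadratic in $s$ while theirs is linear.

\subsection{When $S$ is prescribed}
We use the term \emph{Golod--Shafarevich group} in the weighted sense recalled in \S\ref{s-cut}. It includes every pro-$p$ group with generator rank $d\geq3$ and relation rank $r<d^2/4$.

\begin{Theorem}\label{B}
Let $K/k$ be a finite Galois extension, and let $S,T_0$ be disjoint finite sets of primes of $k$, with $S$ tame. Suppose that some open subgroup of $G_S^{T_0}(K)$ has a Golod--Shafarevich quotient. Let $M/K$ be any finite subextension of $K_S^{T_0}$. Then there are positive-density sets $\mathcal T_1,\dots,\mathcal T_t$ of primes of $k$ such that, for all $T=T_0\cup\{v_1,\dots,v_t\}$ with $v_i\in\mathcal T_i$:
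\begin{enumerate}
\item[(i)] $M\subset K_S^T$;
\item[(ii)] $G_S^T(K)$ is infinite;
\item[(iii)] $G_S^T(K)$ has property (FM).
\end{enumerate}
\end{Theorem}

\begin{coro}\label{coroB}
Let $K/k$ be a finite Galois extension and $S$ a finite tame set of primes of $k$. Suppose that $G_S(K)$ has generator rank $d>2+2\sqrt{r_1(K)+r_2(K)+1}$. Then, for infinitely many finite sets $T$ of primes of $k$, the group $G_S^T(K)$ is infinite, has property (FM), and has the same abelianization as $G_S(K)$ as a $\Gal(K/k)$-module.
\end{coro}

In particular, all the fixed points of $\Gal(K/k)$ on the Frattini quotient survive. The theorem of \cite[\S1.2]{HM} excludes one $\sigma$-uniform image, under a Fontaine--Mazur hypothesis over $k$. The corollary excludes all infinite images unconditionally.

\subsection{Without splitting}

\begin{Theorem}\label{C}
The conclusions of Theorem \ref{A} hold with $S=T=\emptyset$ in the following cases.
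\begin{enumerate}
\item[(a)] $K=k$ has class number prime to $p$ and $[K:\Q]\geq 2s^2+C$, where $C$ is an absolute constant.
\item[(b)] $K/k$ is $F_n/\Q_n$ with $n$ large. Here $p$ is odd, $F$ is a real quadratic field, the index $n$ denotes the $n$th layer of the cyclotomic $\Z_p$-extension, and the $p$-class field towers of the $F_n$ are assumed to have bounded degree over $F_n$.
\end{enumerate}
\end{Theorem}

These theorems do not prove the conjecture for an arbitrary pair $(S,T)$. Nor do they give an example with $T=\emptyset$ over a field of small degree such as $\Q$. The constants are very large.

\subsection{Strategy of the proofs and outline of the paper}
The Chebotarev theorem prescribes the relations of $G_S^T$ only modulo an open subgroup. So both property (FM) and infinitude must follow from approximate relations.

\smallskip
$\bullet$ \emph{Property (FM)} (\S\S\ref{s-tight}--\ref{s-st}). We impose, to second order, the Steinberg relations over a finitely presented nil monoid. The first infinite finitely presented nil semigroup is due to Ivanov-Pogodaev and Kanel-Belov \cite{IK}. To have the precise form we need, we include a short construction by self-simulation. That method goes back to Durand, Romashchenko and Shen \cite{DRS}, and it is combined with Steinberg groups in \cite{OAI} to build a finitely presented periodic group. Our induction on Steinberg relations follows Krsti\'c and McCool \cite{KM}.

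\smallskip
$\bullet$ \emph{Infinitude} (\S\S\ref{s-inf}--\ref{s-cut}). There are too many Steinberg relations to apply the Golod--Shafarevich inequality to the group. We apply it to the ring of coefficients, where only the errors in the relations have to be counted. For Theorem \ref{B} we add Ershov's weighted descent \cite{Er1} and an argument that controls conjugates. Cutting a tower by Frobenius elements is the method of \cite{HMR}.

\smallskip
$\bullet$ \emph{The choice of primes} (Parts \ref{PII} and \ref{PIII}). In Theorem \ref{A} the Steinberg relations are the tame local relations at $S_0$. Modulo the Frattini subgroup, these can be prescribed by a separate Chebotarev condition on each new prime. The Galois action is controlled through Minkowski units, as in \cite{Oz,HM}.

\part{Group-theoretical results}

\section{Tight groups}\label{s-tight}

All subgroups are closed, and $[x,y]=xyx^{-1}y^{-1}$. Let $G$ be a finitely generated pro-$p$ group with lower central series $(\gamma_n)$. Put $\gr_n(G)=\gamma_n/\gamma_n^p\gamma_{n+1}$. Then $\gr(G)=\bigoplus_n\gr_n(G)$ is a graded Lie algebra over $\Fp$, generated by $\gr_1(G)=G/\Phi(G)$. Let $\mathfrak Q(G)$ be the Lie algebra generated by $\gr_1(G)$ with relations $\ker(\bigwedge^2\gr_1(G)\to\gr_2(G))$. It maps onto $\gr(G)$.

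\begin{defi}
A graded Lie algebra $\Ll$ is \emph{narrow} if $\liminf\dim\Ll_n<\infty$. The group $G$ is \emph{tight} if every narrow graded quotient of $\mathfrak Q(G)$ is finite-dimensional.
\end{defi}

Tightness depends only on $G/\gamma_2^p\gamma_3$, and it passes to quotients. It also passes to finite direct products, since a quotient of $\mathfrak Q(G_1\times G_2)$ is the sum of the images of $\mathfrak Q(G_1)$ and $\mathfrak Q(G_2)$.

\begin{prop}\label{tight}
A tight FAb group $G$ has property (FM).
\end{prop}

\begin{proof}
Let $\Gamma$ be a quotient of $G$ such that $\gr(\Gamma)$ is narrow. Then some $\gr_n(\Gamma)$ vanishes, so $\gamma_n(\Gamma)=\gamma_{n+1}(\Gamma)=1$. Being nilpotent and FAb, $\Gamma$ is finite. This settles representations over $\overline\Q_p$, because a compact subgroup of $\Gl_m(\overline\Q_p)$ is $p$-adic analytic and so has finite rank \cite{DDMS}.

Next let $\Gamma$ be the image of $G$ in $\Gl_m$ of a local field of characteristic $p$. By Pink \cite[Corollary 0.5]{Pi}, there are closed normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ of $\Gamma$ such that $\Gamma/\Gamma_1$ is finite, $\Gamma_1/\Gamma_2$ is abelian, $\Gamma_3$ is solvable, and $\Gamma_2/\Gamma_3$ is a continuous image of a compact open subgroup $D$ of $\mathbf H(E)$. Here $\mathbf H$ is a simply connected semisimple group over a local field $E$. As $\Gamma$ is FAb, $\Gamma_2$ is open.

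The Lie algebra $\mathfrak h$ of $\mathbf H$ has no non-zero invariant linear form. Indeed, over $\overline E$ such a form kills the root spaces. Conjugating inside each root ${\rm Sl}_2$ shows that it kills the coroots too, and these span the Cartan subalgebra since $\mathbf H$ is simply connected. As $D$ is Zariski dense, there are $\delta_1,\dots,\delta_r\in D$ with $\sum_i({\rm Ad}\,\delta_i-1)\mathfrak h=\mathfrak h$. So the map $(z_i)\mapsto\prod_i[\delta_i,z_i]$ is a submersion at $1$.

Let $D(j)$ be the congruence subgroups of $D$. By the implicit function theorem there is $c$ such that $[D,D(j)]\supset D(j+c)$ for all large $j$. Hence $\log[D:\gamma_n(D)]=O(n)$, and the same estimate holds for $\Gamma/\Gamma_3$. Thus $\gr(\Gamma/\Gamma_3)$ is narrow and $\Gamma/\Gamma_3$ is finite. So $\Gamma$ is virtually solvable and FAb, hence finite.

Finally let $\Lambda$ be complete Noetherian local (compare \cite{Lu1}). If $\p$ is a prime with $\dim\Lambda/\p\leq1$, then $\Lambda/\p$ is finite or embeds continuously in a local field. So the image of $G$ modulo $\p$ is a finite $p$-group. By Zassenhaus's theorem on solvable linear groups, its derived length is bounded in terms of $m$. These primes intersect in the nilradical of $\Lambda$, which is nilpotent. Therefore the image of $G$ is solvable, hence finite.
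\end{proof}

\section{A nil monoid}

We consider monoids with zero on a finite alphabet, defined by relations $w=0$ and $w=w'$ with $|w|=|w'|$. A word is zero exactly when the relations $w=w'$ can transform it into a word containing a factor declared zero. The monoid is \emph{nil} if every non-empty word has a zero power. It is \emph{quadratic} if all its relations have length $2$.

We shall use the following \emph{blocking} operation. Suppose that the relations have length at most $l$, and fix finitely many lengths $\geq l$. Take the words of these lengths as new letters, and impose all the relations $ab=a'b'$ and $ab=0$ that hold between them. An old relation meets at most two consecutive blocks. So a product of two or more new letters is zero if and only if it was zero before.

\begin{prop}\label{monoid}
There is a quadratic nil monoid with non-zero words of every length.
\end{prop}

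\begin{proof}
By blocking, we may use relations of lengths $2$ and $4$.

\smallskip
\emph{The alphabet.} A \emph{cut} is a non-empty proper subset $I\subset\Z$ such that $j\in I$ and $i\leq j-8$ imply $i\in I$. A \emph{step} is a pair $(I,i)$ with $i\notin I$ such that $I$ and $I\cup\{i\}$ are cuts. Up to translation by $2\Z$ there are finitely many steps. A \emph{control} is a step modulo $2\Z$ together with a \emph{mark} in $\{0,1,2,3,4\}$. A \emph{letter} is a pair $(c,q)$ of controls. We call $c$ its control and $q$ its \emph{value}.

A word is a \emph{path} if the steps of its controls have representatives such that each starts at the cut where the previous one ends. This can be checked on consecutive pairs of letters, and the representatives are unique up to a common translation. Thus a path adds integers to a cut one at a time, and each added integer $i$ carries a mark $\mu(i)$ and a value $f(i)$.

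Let $I_0$ be the set of negative integers. Its union with any subset of $\{0,\dots,7\}$ is a cut. Let $\alpha_1,\dots,\alpha_4$ be the controls that add $0,1,2,3$ to $I_0$ with marks $0$; so $\alpha_3=\alpha_1$ and $\alpha_4=\alpha_2$. Let $\beta_1,\dots,\beta_4$ be those that add $1,3,5,7$ to $I_0$ with marks $1,2,3,4$. The three intermediate cuts are intervals for $\alpha$, and none is an interval for $\beta$. Therefore:
\begin{equation}\label{unmixed}
\text{a path with controls $c_j\in\{\alpha_j,\beta_j\}$, $1\leq j\leq 4$, has $c=\alpha$ or $c=\beta$.}
\end{equation}
A pair of added integers $(2i,2i+1)$ is \emph{legal} if $\mu(2i)=0$ and if the mark $j=\mu(2i+1)$ either is $0$ or satisfies $f(2i)\in\{\alpha_j,\beta_j\}$.

\smallskip
\emph{The relations.} For a quadruple $q$ of controls and $\pi\in\{\alpha,\beta\}$, put
$$\bar q=(q_1,q_2)(q_3,q_4),\qquad \pi[q]=(\pi_1,q_1)(\pi_2,q_2)(\pi_3,q_3)(\pi_4,q_4).$$
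We impose the following relations.
\begin{enumerate}
\item[(a)] A word of length $2$ that is not a path is zero.
\item[(b)] The path adding $i$ and then $j$ to $I$ equals the one adding $j$ and then $i$, whenever both exist. Each integer keeps its mark and value.
\item[(c)] A path adding $0$ and then $1$ to $I_0$ is zero if $(0,1)$ is not legal. Otherwise it equals the same path with both marks set to $0$.
\item[(d)] If $\bar q=\bar q'$ (resp. $\bar q=0$) is one of the relations (a)--(c), then $\pi[q]=\pi[q']$ (resp. $\pi[q]=0$) for $\pi=\alpha,\beta$.
\end{enumerate}
Using (b), any path can be sorted so that it adds its integers in increasing order.

Define a substitution by $\varepsilon(c,q)=(\alpha_1,c)(\alpha_2,q)$. Since $\varepsilon(\bar q)=\alpha[q]$, it respects (a)--(c). In $\varepsilon(\pi[q])$ we can give $1,3,5,7$ the marks $1,2,3,4$ by (c), and then move them to the front by (b). This gives $\varepsilon(\pi[q])=\beta[q]z_\pi$, where $z_\pi$ does not depend on $q$. So $\varepsilon$ respects (d) as well, and $w=0$ implies $\varepsilon(w)=0$.

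\smallskip
\emph{Non-zero words.} Let $w\neq0$ have length $n$. Consider the paths adding $0,\dots,2n-1$ to $I_0$, in any order, such that all pairs $(2i,2i+1)$ are legal and the \emph{decoded word}
$$(f(0),f(1))\cdots(f(2n-2),f(2n-1))$$
equals $w$ in the monoid. This set contains $\varepsilon(w)$. It is stable under the equalities (b) and (c), and its members contain no factor declared zero in (a) or (c).

A factor $\alpha[q]$ of a member gives a factor $\bar q$ of its decoded word. A factor $\beta[q]$ gives, by legality, four consecutive decoded letters $(c_j,q_j)$ with $c_j\in\{\alpha_j,\beta_j\}$. The decoded word is non-zero, so it is a path. By \eqref{unmixed} these four letters form $\alpha[q]$ or $\beta[q]$.

In both cases a relation (d) acts on the decoded word as a defining relation. It also preserves legality, since it changes only values in unmarked pairs or values at odd integers. So our set is stable under all the equalities, and no member has a factor declared zero. Thus $\varepsilon(w)\neq0$. Starting from a single letter, we obtain non-zero words of unbounded length, and their factors have every length.

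\smallskip
\emph{The nil property.} Suppose that $w$ is a shortest non-empty word with no zero power. As $w^2$ is a path, $w$ leads from a cut $I$ to a translate $I+2l$, and $|w|=2l$. The values in $w^n$ are $2l$-periodic. Sort $w^n$. Apart from end pieces of bounded length, it then consists of the pairs appearing in (c). They are legal because $w^n\neq0$, so their marks can be erased. We obtain a factor $\varepsilon(w'^{\,n'})$, where $w'$ is a fixed word of length $l$ and $n'\to\infty$ with $n$. So $w'$ has no zero power, contradicting the choice of $w$.
\end{proof}

\section{Steinberg relations}\label{s-st}

Our indices lie in $\Z/3\Z\times\{1,\dots,5\}$. The first coordinate of $i$ is its \emph{layer} $\bar\imath$. For a non-empty word $w$, call $(i,j,w)$ \emph{admissible} if $i\neq j$ and $\bar\jmath-\bar\imath\equiv|w|\pmod 3$. Symbols such as $x_{ij}(w)$ are used only for admissible triples.

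\begin{prop}\label{lie}
Let $\NN$ be a quadratic nil monoid. Let $\Ll$ be a graded Lie algebra over $\Fp$ generated by elements $x_{ij}(a)$ of degree $1$, where $a$ runs over the letters of $\NN$. Suppose that
\begin{enumerate}
\item[(R1)] $[x_{ij}(a),x_{kl}(b)]=0$ if $j\neq k$ and $i\neq l$;
\item[(R2)] $[x_{ij}(a),x_{jk}(b)]=[x_{ij'}(a'),x_{j'k}(b')]$ if $j\neq j'$ and $ab=a'b'$ in $\NN$;
\item[(R3)] $[x_{ij}(a),x_{jk}(b)]=0$ if $ab=0$ in $\NN$.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item[(i)] There are elements $x_{ij}(w)\in\Ll_{|w|}$, depending only on the class of $w$ and vanishing if $w=0$, such that
$$[x_{ij}(u),x_{kl}(v)]=0\quad(j\neq k,\ i\neq l),\qquad [x_{ij}(u),x_{jk}(v)]=x_{ik}(uv)\quad(i\neq k).$$
\item[(ii)] $\Ll$ is spanned by the $x_{ij}(w)$ and the $d_{ij}(u,v)=[x_{ij}(u),x_{ji}(v)]$. In degrees $\geq4r$, only the $d_{ij}(u,v)$ with $|u|,|v|\geq r$ are needed.
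\item[(iii)] If $\Ll$ is narrow, it is finite-dimensional.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We use induction on $n=|u|+|v|$. For $n=2$, (R2) defines $x_{ik}(ab)$ and the formulas hold. Let $n\geq3$.

For the first formula we may assume that $u=u'u''$ with $u',u''$ non-empty. Choose $h\notin\{i,j,k,l\}$ in the appropriate layer. By induction $x_{ij}(u)=[x_{ih}(u'),x_{hj}(u'')]$, and both entries commute with $x_{kl}(v)$.

For the second, fix an admissible $(i,k,w)$ with $|w|=n$. For $w=uv$ with $|u|=r$, $0<r<n$, and for $j\notin\{i,k\}$ in the layer $\bar\imath+r$, put $c(r,j)=[x_{ij}(u),x_{jk}(v)]$. If $u=u'u''$ and $h\notin\{i,j,k\}$, then $x_{ih}(u')$ commutes with $x_{jk}(v)$. The Jacobi identity gives
$$c(r,j)=[x_{ih}(u'),[x_{hj}(u''),x_{jk}(v)]]=c(|u'|,h).$$
So $c(r,j)=c(r',h)$ whenever $r\neq r'$ and $j\neq h$. There are at least two values of $r$, each with at least three values of $j$. Hence $c$ is constant, and we call its value $x_{ik}(w)$.

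Finally, if $ab$ is a factor of $w$, then $x_{ik}(w)$ is an iterated bracket in which this factor enters only through some $x_{jh}(ab)$. So the dependence on $w$ follows from (R2) and (R3).

(ii) For $h\notin\{i,j\}$ in the appropriate layer, the Jacobi identity gives
\begin{equation}\label{rot}
d_{ij}(u,v'v'')=d_{ih}(uv',v'')-d_{jh}(v',v''u).
\end{equation}
The proposed span contains every bracket of two elements $x$. We must show that it contains $[d_{ij}(u,v),x_{kl}(a)]$. If $\{k,l\}\neq\{i,j\}$, this follows from the Jacobi identity and (i). Otherwise, since $3$ divides $|u|+|v|$, we may assume $|v|\geq2$, and \eqref{rot} reduces us to the previous case. In degree $\geq4r$ we may assume $|v|\geq2r$ and apply \eqref{rot} with $|v'|,|v''|\geq r$.

(iii) Fix $i$ and indices $j_n\neq i$ in the layers $\bar\imath+n$, depending only on $n$ modulo $3$. Let $V_n$ be the span of the $x_{ij_n}(w)$ with $|w|=n$. Each letter $a$ defines a map $V_n\to V_{n+1}$, $z\mapsto[z,x_{j_nj_{n+1}}(a)]$. By (i), these maps satisfy the relations of $\NN$, and their images span $V_{n+1}$.

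Suppose that no $V_n$ is zero, and choose bases. As $\Ll$ is narrow, $\dim V_n$ and $\dim V_{n+1}$ are bounded for infinitely many $n$. As $\Fp$ is finite, there are $n<n'$ for which all the maps $V_n\to V_{n+1}$ and $V_{n'}\to V_{n'+1}$ have the same matrices. Identify $V_{n'}$ with $V_n$. Since the relations are quadratic, this gives a representation of $\NN$ on $V=V_n\oplus\dots\oplus V_{n'-1}$ with $\sum_aVa=V\neq0$. This contradicts Levitzki's theorem that a semigroup of nilpotent matrices is nilpotent.

So $V_n=0$ for large $n$, for each of the finitely many choices of indices. By (ii), $\Ll$ is finite-dimensional.
\end{proof}

\section{A criterion for infinitude}\label{s-inf}

\subsection{The model}
Fix a monoid as in Proposition \ref{monoid}. Let $\Omega$ be its alphabet, put $\omega=|\Omega|$, and let $B=\bigoplus B_n$ be the $\Fp$-algebra with the same presentation. Then $\dim B_1=\omega$ and $1\leq\dim B_n\leq\omega^n$.

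Let $Y$ be a finite set and let $R=\Fp\langle Y\rangle$ be the free algebra, graded by length. With $e_{ij}$ denoting matrix units, put
$$\A_n=\bigoplus_{\bar\jmath-\bar\imath\equiv n}e_{ij}\otimes R_n\otimes B_n,\qquad \A_{\geq n}=\prod_{l\geq n}\A_l .$$
There are $75$ summands in $\A_n$, and $1+\A_{\geq1}$ is a pro-$p$ group. Let $\NN_Y$ be the monoid on $Y\times\Omega$ whose relations are those of our fixed monoid in the second coordinate, the first coordinate being left unchanged. It is quadratic and nil, and it maps multiplicatively to $\bigoplus R_n\otimes B_n$.

Give each $y\in Y$ a weight $\wt(y)\in(0,1)$. The weight of a monomial is the product of the weights of its letters. The weight of a polynomial or power series is the largest weight of its monomials, and the weight of a set is the sum of the weights of its elements. We use the weighted Golod--Shafarevich theorem \cite[\S4]{Er2} in the following form: \emph{if $\mathcal C\subset\bigcup_{n\geq1}R_n$ and $\wt(\mathcal C)<\wt(Y)-1$, then $R/(\mathcal C)$ is infinite-dimensional.}

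Fix a basis of each $B_n$. An element $\gamma\in1+\A_{\geq1}$ then has at most $75\omega^n$ \emph{coefficients} in $R_n$ for each $n\geq1$. Let $\cost(\gamma)$ be the sum of all their weights. If $\wt(y)\leq\delta\leq1/(2\omega)$ for all $y$, then
\begin{equation}\label{cost}
\cost(\gamma)\leq150(\omega\delta)^n\qquad\text{for }\gamma\in1+\A_{\geq n}.
\end{equation}
Call a finite set $Z\subset1+\A_{\geq1}$ \emph{cheap} if $\sum_{\gamma\in Z}\cost(\gamma)<\wt(Y)-1$. We write $\nc Z$ for a normal closure.

\begin{lemm}\label{absorb}
Let $\Gamma\subset1+\A_{\geq1}$ be a subgroup whose components of degree one span $\A_1$. If $Z\subset\Gamma$ is cheap, then $\Gamma/\nc Z$ is infinite.
\end{lemm}

\begin{proof}
Let $R'$ be the quotient of $R$ by the coefficients of the elements of $Z$. It is graded, generated in degree one and infinite-dimensional, so $R'_n\neq0$ for all $n$. Define $\A'$ from $R'$ as above. The image $\Gamma'$ of $\Gamma$ in $1+\A'_{\geq1}$ is a quotient of $\Gamma/\nc Z$.

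If $\Gamma'$ were finite, the augmentation ideal of $\Fp[\Gamma']$ would be nilpotent. Then $(\A_1)^n$ would map to zero in $\A'_n$ for some $n$. But $(\A_1)^n$ contains some $e_{ij}\otimes R_n\otimes B_n$, and $R'_n\otimes B_n\neq0$.
\end{proof}

\subsection{Approximate commutation relations}

\begin{prop}\label{criterion}
Suppose that $m=\lfloor n/(75\omega)\rfloor\geq4\omega$. There is a list of at most $\binom n2$ pairs of vectors in $\Fp^n$ with the following properties. Let $H=F/\nc\RR$ be a minimal pro-$p$ presentation, with $F/\Phi(F)=\Fp^n$.
\begin{enumerate}
\item[(i)] If the bracket of each listed pair vanishes in $\gr_2(H)$, then $H$ is tight.
\item[(ii)] Suppose that $\RR$ consists of $a$ arbitrary relators and $b$ relators of the form $[\varphi,\tau]\tau^{p^2l}$, where $l\in\Z$ and $(\varphi,\tau)$ reduces to a listed pair or to $(0,0)$. If
$$\frac{600\,\omega^2a}{m^2}+\frac{1200\,\omega^3b}{m^3}<1,$$
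then $H$ is infinite.
\end{enumerate}
\end{prop}

\begin{proof}
Take $|Y|=m$ and choose a linear surjection $\pi:\Fp^n\to\A_1$. Consider the span in $\bigwedge^2\Fp^n$ of those $x\wedge x'$ for which $\pi(x)$ and $\pi(x')$ commute. Our list consists of such pairs $(x,x')$ giving a basis of this span.

(i) In $\mathfrak Q(H)$ we have $[x,x']=0$ whenever $\pi(x)$ and $\pi(x')$ commute. In particular $\ker\pi$ is central. For each letter $c$ of $\NN_Y$, lift $e_{ij}c$ to an element $x_{ij}(c)$. These lifts satisfy (R1) and (R3). If $j\neq j'$ and $cd=c'd'$, then both products of
$$e_{ij}c+e_{ij'}c'\qquad\text{and}\qquad e_{jk}d-e_{j'k}d'$$
vanish. Together with (R1), this gives (R2). In any narrow quotient of $\mathfrak Q(H)$, Proposition \ref{lie} applies to the subalgebra generated by the lifts. That subalgebra contains everything of degree $\geq2$.

(ii) Give each $y$ the weight $2/m$, so that $\wt(Y)=2$. Send each element $x$ of a basis of $F$ to $1+\pi(\bar x)$, where $\bar x$ is its class in $\Fp^n$. Every $f\in F$ then maps to $1+\pi(\bar f)$ modulo $\A_{\geq2}$. So the first $a$ relators map into $1+\A_{\geq2}$, and the other $b$ map into $1+\A_{\geq3}$. By \eqref{cost} their images form a cheap set, and Lemma \ref{absorb} applies.
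\end{proof}

\subsection{The elementary group}
Put $X_{ij}(w)=1+e_{ij}w$ for words $w$ of $\NN_Y$. These elements satisfy the formulas of Proposition \ref{lie}(i), read with group commutators. Let $\E$ be the group generated by the $X_{ij}(a)$, where $a$ is a letter.

\begin{lemm}\label{deep}
Every open subgroup of $\E$ contains an open tight subgroup.
\end{lemm}

\begin{proof}
For $n\equiv1\pmod3$ with $n\geq4$, let $\E_n\subset\E$ be generated by the $X_{ij}(w)$ with $|w|\in\{n,n+3\}$. For large $n$ it lies in any given open subgroup. Blocking $\NN_Y$ with the lengths $n$ and $n+3$ gives a quadratic nil monoid, and the generators of $\E_n$ satisfy (R1)--(R3) for it. So $\E_n$ is tight.

It remains to show that $\E_n$ is open. Every word of length at least $r=n(n+3)$ is a product of blocks of lengths $n$ and $n+3$. So $\E_n$ contains all $X_{ij}(w)$ with $|w|\geq r$. Apply Proposition \ref{lie}(ii) to $\gr(\E)$. For each $l\geq4r$, it shows that $\E_n\cap\gamma_l(\E)$ maps onto $\gr_l(\E)$, hence onto $\gamma_l(\E)/\gamma_{l+1}(\E)$. By successive approximation, $\E_n\supset\gamma_{4r}(\E)$. This subgroup is open, because $\E$ is generated by finitely many elements of order $p$.
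\end{proof}

\section{Cutting a Golod--Shafarevich group}\label{s-cut}

Let $F$ be the free pro-$p$ group on a finite set $X$ with weights in $(0,1)$. Embed $F$ in the algebra of non-commutative power series over $\Fp$ by $x\mapsto1+\xi_x$, where $\xi_x$ has the weight of $x$. The weight of $f\in F$ is that of the series $f-1$. We call a pro-$p$ group \emph{Golod--Shafarevich} if it has a finite presentation $\langle X\mid\RR\rangle$ with $\wt(\RR)<\wt(X)-1$ for some weights.

\subsection{Descent}
The descent and the rescaling of weights in the next proof are Ershov's \cite{Er1}.

\begin{lemm}\label{descent}
Every Golod--Shafarevich group has an open subgroup that maps onto $\E/\nc Z$, for some $Y$ with weights at most $1/(2\omega)$ and some cheap set $Z\subset\E$.
\end{lemm}

\begin{proof}
We describe two operations on a presentation $\langle X\mid\RR\rangle$.

\smallskip
\emph{Removing linear terms.} Order $X$ by decreasing weight, and put the span of $\RR$ in $F/\Phi(F)$ in reduced echelon form. Let $X_0$ be the set of pivots. The coefficients of the relators at $X_0$ form a matrix of rank $|X_0|$. A non-zero term in a non-zero maximal minor assigns to the $x\in X_0$ distinct relators in which $\xi_x$ occurs linearly. So $\wt(X_0)\leq\wt(\RR)$.

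Multiply each pivot by suitable powers of later non-pivot generators. This change of basis preserves weights, and afterwards $X_0$ spans the image of $\RR$. Put $X'=X\setminus X_0$. Killing $X_0$ gives a quotient $\langle X'\mid\RR'\rangle$ whose relators lie in the Frattini subgroup, with
$$\wt(X')\geq\wt(X)-\wt(\RR)>1,\qquad\wt(\RR')\leq\wt(\RR).$$

\emph{Passing to index $p$.} Let $x_0\in X'$ have weight $w$. Let $F_0$ be the kernel of the character $F\to\Fp$ dual to $x_0$; it contains $\RR$. The group $F_0$ is free on $x_0^p$ and the commutators $[x_0,[x_0,\dots,x]]$ with $x\neq x_0$ and $k$ copies of $x_0$, $0\leq k<p$. Their terms of largest weight are $\xi_{x_0}^p$ and $({\rm ad}\,\xi_{x_0})^k\xi_x$. These generate a free algebra, because their lexicographically first monomials $\xi_{x_0}^p$ and $\xi_{x_0}^k\xi_x$ form a prefix code. So the weight defined by this basis of $F_0$ is the restriction of the weight on $F$.

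The commutators $[x_0,[x_0,\dots,r]]$ with $r\in\RR$ and $0\leq k<p$ are defining relators for the image of $F_0$. Thus $\wt(X)-1$ is multiplied by exactly $1+w+\dots+w^{p-1}$, and $\wt(\RR)$ by at most this factor.

\smallskip
Apply the second operation successively to all $x_0\in X'$. This leads to the kernel of $F\to\Fp^{X'}$, with total factor at least $1+\wt(X')>2$. Repeat the whole procedure many times, and finish with the first operation. We obtain quotients $\langle X'\mid\RR'\rangle$ of open subgroups, with relators in the Frattini subgroup, such that $h=\wt(X')$ is arbitrarily large and $\wt(\RR')=O(h)$.

Sort $X'$ by decreasing weight and cut it into consecutive packets of $c=75\omega$ elements, leaving fewer than $c$ over. Let $Y$ be the set of packets, and let $w_y$ be the least weight in the packet $y$. Then $h\leq c+c\sum w_y$. Put $\theta=2/\sum w_y=O(1/h)$ and $\wt(y)=\theta w_y$, so that $\wt(Y)=2$. For large $h$ we have $\theta\leq1/(2\omega)$.

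Send the elements of the packet $y$ bijectively to the $X_{ij}((y,a))$, $a\in\Omega$, and send the leftover generators to $1$. This maps the free group on $X'$ onto $\E$. Let $Z$ be the image of $\RR'$. The coefficients in $R_n$ of the image of $r\in\RR'$ have weight at most $\theta^n\wt(r)$, and they vanish for $n=1$. So the total cost of $Z$ is at most $150(\omega\theta)^2\wt(\RR')=O(1/h)$. Hence $Z$ is cheap for large $h$.
\end{proof}

\subsection{Conjugate quotients}
Splitting a prime kills a whole conjugacy class in the ambient Galois group. We must therefore deal with all the conjugates of the quotient given by Lemma \ref{descent}.

\begin{theo}\label{cut}
Let $\G$ be a profinite group with an open normal finitely generated FAb pro-$p$ subgroup $G$. Suppose that some open subgroup of $G$ has a Golod--Shafarevich quotient. Let $G_0\subset G$ be open and normal in $\G$. Then there are $g_1,\dots,g_t\in G_0$ and an open normal subgroup $O\subset G_0$ of $\G$ such that, for all $g_i'\in g_iO$, the group $G/\nc{g_1',\dots,g_t'}_\G$ is infinite and has property (FM).
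\end{theo}

\begin{proof}
By Lemma \ref{descent}, an open subgroup $U_1\subset G$ maps onto $\E/\nc Z$ with $Z$ cheap. Choose $U\subset U_1\cap G_0$ open and normal in $\G$, and let $N$ be the kernel of this map on $U$.

\smallskip
\emph{Step 1: a family stable under perturbation.} Let $\mathcal F$ be the family of normal subgroups $D$ of $\G$, contained in $U$, that have trivial image in $\E/\nc{Z'}$ for some cheap set $Z'$ with $Z\subset Z'\subset\E$. The trivial subgroup lies in $\mathcal F$. By Lemma \ref{absorb}, $DN$ is not open for any $D\in\mathcal F$. We claim:
\begin{itemize}
\item[$(*)$] For $D\in\mathcal F$ and $t\geq1$ there is an open normal subgroup $O\subset U$ of $\G$ such that $D\nc{o_1,\dots,o_t}_\G\in\mathcal F$ for all $o_i\in O$.
\end{itemize}
Indeed, $\nc{o_1,\dots,o_t}_\G$ is normally generated in $U_1$ by $t[\G:U_1]$ elements of $O$. If $O$ is small enough, their images lift to $\E\cap(1+\A_{\geq n})$, with $n$ as large as we please. By \eqref{cost}, adding these lifts to $Z'$ leaves it cheap.

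\smallskip
\emph{Step 2: making the conjugates independent.} For $J\subset\G/U$, put $N_J=\prod_{g\in J}N^g$. Let $\mathcal J(D)$ be the finite set of those $J$ for which $DN_J$ is not open. Choose $D\in\mathcal F$ with $\mathcal J(D)$ minimal. Then
\begin{equation}\label{stable}
\mathcal J(D')=\mathcal J(D)\quad\text{for all $D'\in\mathcal F$ containing $D$.}
\end{equation}
Since $\{1\}\in\mathcal J(D)$, we can choose a maximal $J\in\mathcal J(D)$ containing $1$. Put $M=DN_J$. If $M^g\neq M$, then $J\cup Jg$ is strictly larger than $J$, so $MM^g$ is open. Thus the distinct conjugates $M_1,\dots,M_l$ of $M$ have pairwise open products. Put $M_0=\bigcap_iM_i$, a normal subgroup of $\G$.

The embedding $U/M_0\to\prod_iU/M_i$ has open image. To see this, fix $i$. Each $M_j$ with $j\neq i$ has open image in $U/M_i$. In a FAb group the commutator of two open subgroups is open. So an iterated commutator of all these $M_j$ has open image in $U/M_i$, and it has trivial image in the other factors.

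Each $U/M_i\simeq U/M$ is a quotient of $U/N$, hence of an open subgroup of $\E$. By Lemma \ref{deep}, it has arbitrarily small open tight subgroups. Taking a product of such subgroups, we find an open subgroup $V$ with $M_0\subset V\subset U$ such that $V/M_0$ is tight.

\smallskip
\emph{Step 3: choosing the relators.} The subgroup $V'=\gamma_2(V)^p\gamma_3(V)$ is open, because $G$ is FAb. Choose $g_1,\dots,g_t\in M_0$, with $t\geq1$, generating $M_0V'/V'$. Choose $O\subset V'$ as in $(*)$. Let $g_i'=g_io_i$ with $o_i\in O$, and put $C=\nc{g_1',\dots,g_t'}_\G$.

We have $C\subset M_0O\subset V$ and $CV'=M_0V'$. So $V/C$ is tight, and $G/C$ has property (FM) by Proposition \ref{tight}. On the other hand $C\subset D'N_J$, where $D'=D\nc{o_1,\dots,o_t}_\G$ lies in $\mathcal F$. By \eqref{stable}, $D'N_J$ is not open. So $G/C$ is infinite.
\end{proof}

\part{Arithmetic results}\label{PII}

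\section{Characters, relations and primes}

For a number field $L$, put
$$V_S^T(L)=\{a\in L^\times:\ p\mid v(a)\text{ for all primes }v\notin T,\ \ a\in L_v^{\times p}\text{ for }v\in S\}/L^{\times p}.$$
Let $U_v$ be the unit group of $L_v$. Characters take values in $\Fp$, and we identify the characters of $L_v^\times$ with local Galois characters. We use two standard facts; see \cite{Gr}, \cite[Chapters 6 and 11]{Ko} and \cite[\S10.7]{NSW}. The first is a form of the Gras--Munnier theorem.

\begin{prop}\label{GM}
Let $S,T,Z_1,Z_2$ be disjoint finite sets of primes. Suppose given characters $\chi_v$ of $L_v^\times$ for $v\in Z_1$, and of $U_v$ for $v\in Z_2$. They come from a character of $G^T_{S\cup Z_1\cup Z_2}(L)$ if and only if $\sum_v\chi_v$ vanishes on $V_S^{T\cup Z_1}(L)$.
\end{prop}

\begin{proof}
By class field theory, the kernel of the map from $\prod_{Z_1}L_v^\times/L_v^{\times p}\times\prod_{Z_2}U_v/U_v^p$ to the Frattini quotient is the image of $V_S^{T\cup Z_1}(L)$.
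\end{proof}

\begin{prop}\label{Koch}
Let $\Sigma$ be tame. A minimal presentation of $G_\Sigma^T(L)$ can be defined by the local relators $[\varphi_v,\tau_v]\tau_v^{1-{\rm N}v}$, for $v\in\Sigma$ with ${\rm N}v\equiv1\pmod p$, together with at most $\dim V_\Sigma^T(L)$ further relators. Here $\varphi_v$ lifts a Frobenius element and $\tau_v$ lifts a generator of inertia.
\end{prop}

\begin{proof}
By duality, we must embed in $V_\Sigma^T(L)^*$ the classes in $H^2(G_\Sigma^T(L),\Fp)$ that vanish locally at $\Sigma$. Such a class vanishes locally everywhere, so its central embedding problem has a solution over $L$. Compare this solution with local solutions that are trivial at $T$ and at infinity, and unramified at the other primes outside $\Sigma$. The differences are local characters, and their sum defines an element of $V_\Sigma^T(L)^*$ which depends only on the class, and does so linearly. If this element vanishes, class field theory gives a twist of the solution that factors through $G_\Sigma^T(L)$. The class is then zero.
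\end{proof}

Now let $L/k$ be Galois and put $L'=L(\mu_p)$. Fix $e\geq1$ such that $\Gal(L(\mu_{p^{e+1}})/L')$ is not killed by $p$. Let $V_0\subset L^\times/L^{\times p}$ consist of the classes that become $p$th powers in $L(\mu_{p^\infty})$. By Kummer theory over $L'$, we have $\dim V_0\leq2$.

\begin{lemm}\label{cheb}
Let $W\subset L^\times/L^{\times p}$ be a finite subgroup and let $f\in W^*$. A positive density of primes $q$ of $k$ split completely in $L'$, satisfy ${\rm N}q\not\equiv1\pmod{p^{e+1}}$, and lie below a prime $\q$ of $L$ such that some non-zero character of $U_\q$ induces $f$ on $W$. If $f$ vanishes on $W\cap V_0$, the same holds with ${\rm N}q\equiv1\pmod{p^{e+1}}$.
\end{lemm}

\begin{proof}
View $f$ as an element of $\Gal(L'(\sqrt[p]W)/L')$. By the choice of $e$, it has an extension acting non-trivially on $\mu_{p^{e+1}}$. If $f$ vanishes on $W\cap V_0$, it also has an extension acting trivially. Apply the Chebotarev theorem over $k$, and take the $p$th power residue symbol at $\q$.
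\end{proof}

\section{On the freeness of $T$-units}

We now take the setting of Theorem \ref{A}. Put $L=K_S^T$, $\Delta=\Gal(L/k)$ and $V=V_S^T(L)$. Thus $|\Delta|=g$ and $G_S^T(L)=1$. The following is a variant of the theorem on Minkowski units in \cite{HM}, which builds on \cite{Oz}.

\begin{prop}\label{free}
We have $\dim V\leq gu$. Moreover, there is $c=c(g,\nu)$ such that the linear forms on $V$ vanishing on $V\cap V_0$ contain a free $\Fp[\Delta]$-module of rank at least $u-c$.
\end{prop}

\begin{proof}
All implied constants depend only on $g$ and $\nu$. A submodule of codimension $l$ in a free module of rank $n$ contains a free module of rank $n-l$: intersect it with the $\Fp$-span of a basis. Also, free submodules over a group algebra are direct summands. So for the second claim it suffices to find a free submodule of $V$ of rank $u-O(1)$.

Since $G_S^T(L)=1$, the $T$-class group of $L$ has order prime to $p$. So $V^T(L)$ is the group of $T$-units modulo $p$th powers. It has dimension at most $gu$, and $V$ has codimension at most $g\nu$ in it. By the Dirichlet--Herbrand theorem, the composition factors of $V$ are those of $\Fp[\Delta]^u$, up to $O(1)$.

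Let $P$ be a Sylow $p$-subgroup of $\Delta$ and put $F=L^P$. By inflation--restriction, the classes in $V^P$ that come from $F^\times$ have codimension at most $\dim H^2(P,\mu_p(L))=O(1)$. They come from $V^{T'}(F)$, where $T'$ is the union of $T$ and the primes ramified in $L/k$. The $p$-part of the $T$-class group of $F$ is a quotient of $P$, again because $G_S^T(L)=1$. Hence
$$\dim V^P\leq[F:k]u+O(1).$$

As a $P$-module, $V$ embeds in a free module of rank $\dim V^P$, and we have just shown that the codimension is $O(1)$. So over $P$, the module $V$ is the sum of a free module and a module of dimension $O(1)$. Now $V$ is a direct summand of ${\rm Ind}_P^\Delta V$. By the Krull--Schmidt theorem, $V$ is the sum of a projective $\Fp[\Delta]$-module $Q$ and a module of dimension $O(1)$.

The Cartan matrix of $\Fp[\Delta]$ is invertible over $\Q$. It is the identity if $p\nmid g$, and only finitely many pairs $(\Delta,p)$ have $p\mid g$. So the multiplicities of the indecomposable projectives in $Q$ and in $\Fp[\Delta]^u$ differ by $O(1)$.
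\end{proof}

\part{Proof of the main results}\label{PIII}

\section{Proof of Theorem \ref{A}}

We keep the notation of Proposition \ref{free}. Put $\lambda=u-c$ and $n=\lfloor\sqrt\lambda\rfloor$. By taking $A(g,\nu)$ large, we ensure that $n\geq s$ and that $n$ is as large as we wish in terms of $g$ and $\nu$. In particular, we may assume that $\lambda'=\lambda-gn$ is at least $\binom n2$. Choose linear forms
$$f_i\quad(1\leq i\leq\lambda'),\qquad f_{j,\sigma}\quad(1\leq j\leq n,\ \sigma\in\Delta)$$
on $V$ that vanish on $V\cap V_0$ and form a basis of a free $\Fp[\Delta]$-module. Extend the list of Proposition \ref{criterion} by pairs $(0,0)$ to a list $(y_i,w_i)$, $1\leq i\leq\lambda'$.

\subsection{The auxiliary primes}
By Lemma \ref{cheb}, choose distinct tame primes $v_i\notin S\cup T$ of $k$, totally split in $L$, with ${\rm N}v_i\equiv1\pmod{p^{e+1}}$. We require a prime $\p_i\mid v_i$ of $L$ such that a non-zero character of $U_{\p_i}$ induces $f_i$. Put $S_1=\{v_1,\dots,v_{\lambda'}\}$.

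Let $\varphi_i$ be a Frobenius element and $\tau_i$ a generator of inertia in the local pro-$p$ Galois group at $v_i$. They form a basis of its Frattini quotient. So there are characters $\chi_{ij}$ of $k_{v_i}^\times=L_{\p_i}^\times$ with
$$(\chi_{ij}(\varphi_i))_{1\leq j\leq n}=y_i,\qquad(\chi_{ij}(\tau_i))_{1\leq j\leq n}=w_i.$$

\subsection{The sets $\mathcal S_j$}
Put $W=V_S^{T\cup S_1}(L)\supset V$, and extend each $f_{j,\sigma}$ to $W$. Evaluating $\chi_{ij}$ at $\p_i$, define
\begin{equation}\label{psi}
\psi_j=-\sum_i\chi_{ij}+\sum_{\sigma\in\Delta}(\sigma-1)f_{j,\sigma}\ \in W^*.
\end{equation}
The second sum is the element used in \cite{HM}. For $1\leq j\leq n$, let $\mathcal S_j$ be the set of tame primes outside $S\cup S_1\cup T$ that Lemma \ref{cheb} attaches to $\psi_j$, with norm not congruent to $1$ modulo $p^{e+1}$. We make these sets disjoint by prescribing distinct residues for the norm modulo a large auxiliary prime.

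Take any $q_j\in\mathcal S_j$ for $1\leq j\leq n$, with the corresponding primes $\q_j$ of $L$. Put
$$\Sigma=S\cup S_1\cup\{q_1,\dots,q_n\},\qquad H=G_\Sigma^T(L).$$
Then $H$ is an open subgroup of $G_\Sigma^T(K)$. We prove (i)--(iii) for every such $\Sigma$. The theorem follows by fixing $q_{s+1},\dots,q_n$ and putting $S_0=S_1\cup\{q_{s+1},\dots,q_n\}$.

\subsection{Generators and fixed points}
The second sum in \eqref{psi} vanishes on $\Delta$-invariant classes, and so on the image of $V_S^{T\cup S_1}(k)$. Apply Proposition \ref{GM} over $k$. It gives a character $\chi_j$ of $G^T_{S\cup S_1\cup\{q_j\}}(k)$ that is ramified at $q_j$ and has component $\chi_{ij}$ at $v_i$. By their ramification at the $q_j$, the restrictions of $\chi_1,\dots,\chi_n$ to $H$ are independent.

We claim that they span $H^1(H,\Fp)$. Since $G_S^T(L)=1$, a character of $H$ is determined by its restrictions to the unit groups at the primes above the $v_i$ and $q_j$. By Proposition \ref{GM}, these restrictions give a relation
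$$\sum_ia_if_i+\sum_jb_j\psi_j|_V=0,\qquad a_i,b_j\in\Fp[\Delta].$$
On $V$, each $\chi_{ij}$ is a multiple of $f_i$. Comparing the coefficients of $f_{j,\sigma}$ gives $b_j(\sigma-1)=0$ for all $\sigma$. So each $b_j$ is a scalar multiple of $\sum_\sigma\sigma$, and the $b_j$ determine the $a_i$. The space of relations therefore has dimension at most $n$, which proves the claim.

Use $(\chi_j)$ to identify $H/\Phi(H)$ with $\Fp^n$. As the $\chi_j$ are defined over $k$, the group $\Delta$ acts trivially on this quotient. Generators $x_j$ of inertia at the $\q_j$ give a basis of it. Their images in the Frattini quotient of $G_\Sigma^T(K)$ are fixed by $\Gal(K/k)$, and the $\chi_j$ show that they are independent there. This proves (i).

\subsection{Property (FM)}
The order of $x_j$ in $H^{ab}$ is a power of $p$ dividing ${\rm N}q_j-1$. So $p^e$ kills $H^{ab}$. Since $p^{e+1}$ divides ${\rm N}v_i-1$, the tame relation at $\p_i$ gives
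$$[\varphi_i,\tau_i]=\tau_i^{{\rm N}v_i-1}\in\gamma_2(H)^p.$$
Thus $[y_i,w_i]=0$ in $\gr_2(H)$ for all $i$. By Proposition \ref{criterion}(i), $H$ is tight. Now (iii) follows from Proposition \ref{tight}.

\subsection{Infinitude}
Present $H$ as in Proposition \ref{Koch}. At each prime above $v_i$, use conjugates of $\varphi_i$ and $\tau_i$. They still reduce to $(y_i,w_i)$, because $\Delta$ acts trivially. As $p^2$ divides ${\rm N}v_i-1$, these primes give $b\leq g(n+1)^2$ relators of the special form in Proposition \ref{criterion}(ii).

There are at most $g(\nu+n)$ other local relators. Moreover, $V_\Sigma^T(L)$ lies in the common kernel of the $g\lambda'$ independent forms $\sigma f_i$. Its dimension is therefore at most $gu-g\lambda'=gc+g^2n$. So the number of remaining relators is
$$a\leq g(\nu+n)+gc+g^2n.$$
Hence $a=O(n)$ and $b=O(n^2)$, while $m=\lfloor n/(75\omega)\rfloor$. The inequality of Proposition \ref{criterion}(ii) holds once $n$ is large in terms of $g$ and $\nu$. This proves (ii). \qed

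\section{Proof of Theorem \ref{B}}

Apply Theorem \ref{cut} to $\G=\Gal(K_S^{T_0}/k)$ and $G=G_S^{T_0}(K)$, with $G_0$ an open normal subgroup of $\G$ fixing $M$. Let $\mathcal T_i$ be the set of primes of $k$ outside $S\cup T_0$, unramified in $K$, whose Frobenius class in $\G/O$ is that of $g_i$. It has positive density by the Chebotarev theorem.

A prime $v_i\in\mathcal T_i$ has a Frobenius element $g_i'\in g_iO\subset G_0$. So it splits completely in $M$, and
$$G_S^T(K)=G/\nc{g_1',\dots,g_t'}_\G .$$
By Theorem \ref{cut}, this group is infinite and has property (FM). \qed

\section{Applications}

\begin{proof}[Proof of Corollary \ref{coroB} and of the theorem of \S1.2]
By Shafarevich's bound \cite[Chapter 11]{Ko}, the relation rank of $G_S(K)$ satisfies $r\leq d+r_1(K)+r_2(K)$. Under the hypothesis of the corollary, this is less than $d^2/4$. In the theorem of \S1.2 we have $r=d=|S|\geq5$, so again $r<d^2/4$. Giving each generator the weight $2/d$ shows that $G_S(K)$ is Golod--Shafarevich. Apply Theorem \ref{B} with $T_0=\emptyset$, taking for $M$ the maximal abelian subextension of $K_S/K$.
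\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
In case (a) we have $g=1$, $\nu=0$ and $u\geq[K:\Q]/2$. So $C=2A(1,0)$ works.

In case (b), $g$ is bounded by hypothesis. No archimedean place ramifies in $F_n/\Q_n$, and every rational prime is finitely decomposed in the cyclotomic $\Z_p$-extension. So $\nu$ is bounded too, whereas $u=p^n$ tends to infinity. Theorem \ref{A} therefore applies for large $n$.
\end{proof}

\end{document}
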